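\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{rdlem}{Reduction Lemma}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{On Existence of Stationary Stars without Axial Symmetry\\ in General Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
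The Dedekind ellipsoids of Newtonian gravity raise the question whether an isolated, stationary perfect fluid in general relativity has to be axisymmetric. We show that it does not. We construct a rotating liquid star, made of three layers and surrounded by an asymptotically flat vacuum, whose only continuous symmetry is time translation. We also construct a smooth polytropic solution, of finite mass and infinite extent, with the same property.
\end{abstract}

\section{Introduction}

Consider an asymptotically flat spacetime whose matter is a perfect fluid in equilibrium. A basic question is how much symmetry the equilibrium forces. A static star is spherical under standard assumptions on the equation of state \cite{MA}. For stationary stars, L. Lindblom \cite{L76} proved axial symmetry when the fluid is viscous and conducts heat. Dissipation makes the motion rigid, and the rigid motion supplies the second Killing field. His argument does not apply to a perfect fluid with shear. We refer to \cite{L92} for a survey.

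In Newtonian gravity dissipation cannot be dispensed with. The Dedekind ellipsoids are triaxial figures that stay at rest while the liquid circulates inside them \cite{Ch}. Such a figure has no reason to radiate, and S. Chandrasekhar and D. Elbert \cite{CE} began the search for a relativistic counterpart by computing its first post-Newtonian correction. N. G\"urlebeck and D. Petroff \cite{GP} later generalized this computation. Behind these works lies the following question.

\vspace{.2cm}
\noindent\underline{Axisymmetry Problem}:\\
\indent\emph{Is there a stationary, asymptotically flat solution of the Einstein equations with a perfect fluid source that is not axisymmetric?}
\vspace{.2cm}

To our knowledge, no such solution has been constructed. The results of \cite{CE,GP} are approximations. The rotating stars whose existence was proved by U. Heilig \cite{He} and T. Makino \cite{Mak} are axisymmetric. L. Andersson, R. Beig and B. Schmidt \cite{ABS} obtained static bodies without symmetry, but these are elastic solids and are held in shape by shear stresses.

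In this paper we answer the question affirmatively.

\begin{mainthm}
There exist stationary, asymptotically flat perfect fluid solutions on $\R\times\R^3$, with $0\le p\le\rho$, whose only Killing fields are the constant multiples of $\pa_t$. They exist in each of the following two classes.

{\bf (A)} Let $m\ge4$, and let $\rho_1(p),\rho_2(p),\rho_3(p)$ be any smooth equations of state with $0<\rho_1(0)<\rho_2(0)<\rho_3(0)$. The fluid fills a compact ball made of three nested layers, and the $i$-th layer from the center obeys $\rho=\rho_i(p)$. The interfaces are $C^m$ spheres, and the solution is $C^m$ up to them from each side. The velocity is tangent to them. The pressure is continuous, positive inside the star and zero on its surface. The total angular momentum is not zero. Even on the vacuum exterior alone, every Killing field commuting with $\pa_t$ is a multiple of $\pa_t$.

{\bf (B)} The solution is smooth and obeys a single polytropic equation of state $p=Kn^{1+1/q}$, $\rho=n+qp$, for some $K>0$ and some $q$ close to $5$. The density is positive and is $O(r^{-q})$ at infinity.
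\end{mainthm}

\begin{rmk}
Our solutions have weak gravitational fields, and they are not continuations of the Dedekind ellipsoids themselves. In (A) the density and the tangential velocity jump at the interfaces. The density jumps upward in the outward direction, so these stars should not be expected to be stable. We have not found an example that has compact support, a single barotropic equation of state and a continuous velocity all at once. That case remains open.
\end{rmk}

The proof follows the scheme that P. Miao \cite{Mi} used for Bartnik's static extension problem. One replaces the field equations by a gauge-fixed elliptic system, locates the obstructions by spherical harmonics, removes them with a finite symmetry group, and applies the Implicit Function Theorem. Here the group has a second task: it selects a non-axisymmetric flow from a multiple eigenspace of curl. The use of the Newtonian limit is as in \cite{He,ABS}. In case (A) the interface conditions lose a derivative, and we solve them by a one-sided estimate which is the main analytic point of the paper.

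\section{Preliminary}

We write $g_o$ for the Minkowski metric and $r=|x|$. When applied to objects on $\R^3$, the symbols $\na,\dv,\curl,\triangle$ are Euclidean, and we identify vector fields with $1$-forms.

\begin{definition}
A {\bf stationary, asymptotically flat perfect fluid solution} consists of a $C^{1,1}$ Lorentzian metric $g$ on $\R\times\R^3$ and piecewise $C^1$ fields $\rho,p,u$ with $g(u,u)=-1$, all independent of $t$. We require that $\pa_t$ be timelike, that $\pa^j(g-g_o)=O(r^{-3/4-j})$ for $j\le2$, and that almost everywhere
\begin{equation}\label{einstein}
Ric-\tfrac12Rg=2\ka T,\qquad T=(\rho+p)u^\flat\otimes u^\flat+pg .
\end{equation}
\end{definition}

The physical value of $\ka$ is $4\pi$. Any $\ka>0$ will do, because multiplying $g$ by $\ka/4\pi$ and rescaling the coordinates restores that value without changing $\rho$ and $p$. We use two small parameters $\mu,\tau$ and set
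$$\ka=\mu^2,\qquad \ep=\mu\tau .$$

We write an equation of state in terms of the enthalpy $h$ as $p=P(h)$, $n=P'(h)$, $\rho=hn-P$. A smooth function $\rho(p)$ with $\rho(0)=\sigma>0$, extended to small negative $p$, takes this form with $h=\exp\int_0^p dp/(\rho+p)$. Then $P(1)=0$ and $n(1)=\sigma$. With $\pi=hu^\flat$ we have
\begin{equation}\label{euler}
\dv_gT=\dv_g(nu)\,\pi+n\,i_ud\pi .
\end{equation}

We use two kinds of motion, each involving a constant $E>0$. A fluid {\bf at rest} has $u=\pa_t/N$ and $h=E/N$, where $N=\sqrt{-g_{00}}$. Its acceleration is $d\log N$, so $\dv_gT=0$. A {\bf Beltrami flow} is given by a $1$-form $a$ on a domain of $\R^3$ through
\begin{equation}\label{flow}
\pi=-E\,dt+\ep a,\qquad h^2=-g^{-1}(\pi,\pi),\qquad j^i=\ep^{-1}\sqrt{-\det g}\;nu^i ,
\end{equation}
subject to
\begin{equation}\label{beltrami}
\curl a=\la j
\end{equation}
for a constant $\la\ne0$. Then $\dv j=0$, which means $\dv_g(nu)=0$. Also $i_ud\pi=0$, because the spatial part of $u$ is parallel to $\curl a$. Hence $\dv_gT=0$ by (\ref{euler}). (See \cite{MYZ} for such flows in Newtonian gas dynamics.)

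Let $\omega_\alpha=g_{\alpha\beta}g^{\gamma\delta}\Gamma^\beta_{\gamma\delta}$, and let $\mathcal S$ denote symmetrization. The reduced equations are
\begin{equation}\label{reduced}
Ric-\mathcal S(\na_g\omega)=2\ka\big(T-\tfrac12(\mathrm{tr}_gT)g\big).
\end{equation}
Their left side is $-\frac12g^{ij}\pa_i\pa_jg_{\alpha\beta}$ plus terms quadratic in $\pa g$. The next lemma is the stationary counterpart of the Reduction Lemma in \cite{Mi}.

\begin{rdlem}
Let $g$ be a $t$-independent $C^{1,1}$ metric with the decay in Definition 1, and suppose that $\sup(|g-g_o|+(1+r)|\pa g|)=\delta$ is sufficiently small. If (\ref{reduced}) holds and $\dv_gT=0$ in distributions, then $\omega=0$, so (\ref{einstein}) holds.
\end{rdlem}

\begin{proof}
The contracted Bianchi identity holds in distributions, as one sees by mollifying $g$. Hence
$$\int_{\R^3}\big\langle \mathcal S(\na_g\omega)-\tfrac12(\dv_g\omega)g,\ \na_g\upsilon\big\rangle_g\sqrt{-\det g}\;dx=0$$
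for every $t$-independent $1$-form $\upsilon$ with compact spatial support. By the decay of $\omega$ we may take $\upsilon=(-\omega_0,\omega_1,\omega_2,\omega_3)$. If $g$ is replaced by $g_o$ in this integral, with $\omega$ fixed, integration by parts gives $\frac12\|\pa\omega\|^2_{L^2}$. The replacement changes the integral by at most $C\delta(\|\pa\omega\|_{L^2}^2+\|\omega/r\|_{L^2}^2)$. Hardy's inequality now gives $\omega=0$.
\end{proof}

Our gravitational unknown is $k=(k_{00},k_{ij},w_i)$, where
$$g_{00}=-1+\ka k_{00},\qquad g_{ij}=\delta_{ij}+\ka k_{ij},\qquad g_{0i}=\ka\ep w_i .$$
Regard $\ka$ and $\ep$ for a moment as independent. Both sides of (\ref{reduced}) vanish when $\ka=0$. Their $0i$ components, and also $u^i$, vanish when $\ep=0$, by symmetry under $t\mapsto-t$. We divide the $0i$ equations by $\ka\ep$ and the others by $\ka$, and call the result the {\bf scaled system}. The scaled system and the current $j$ extend smoothly to zero values of the parameters. At $\mu=0$ they are
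\begin{equation}\label{newton}
\triangle k_{00}=-2\rho,\qquad\triangle k_{ij}=-2\rho\,\delta_{ij},\qquad\triangle w=4\rho a,\qquad j=\rho a,
\end{equation}
where $a=0$ in a region at rest. Thus $U=-k_{00}/2$ becomes the Newtonian potential.

Let $H^\alpha_\beta$ be the weighted Sobolev space of order $\alpha$ and decay rate $\beta$, with
$$\|f\|^2=\|f\|^2_{H^\alpha(r<16)}+\sum_{j\ge0}4^{j\beta}\|f(2^j\,\cdot)\|^2_{H^\alpha(8<r<32)} .$$
For $\alpha>\frac32$ its elements are $O(r^{-\beta})$, and $H^\alpha_\beta\cdot H^\alpha_{\beta'}\subset H^\alpha_{\beta+\beta'}$. We will use the following result of \cite{McO}.

\vspace{.2cm}
\noindent\underline{Fact}: \emph{For non-integer $\beta>0$, the Laplacian is an isomorphism from $H^{\alpha+2}_\beta$ onto the set of $f\in H^\alpha_{\beta+2}$ that are orthogonal to all harmonic polynomials of degree less than $\beta-1$.}
\vspace{.2cm}

Finally we fix the symmetry. In case (A), let $G\cong\Z_2\times\Z_2$ be the group of diagonal matrices in $SO(3)$, with the character $\chi(A)=A_{33}$. In case (B), let $G$ be the tetrahedral group generated by these matrices and the cyclic permutation of the coordinates, with $\chi=1$. The group acts on spacetime by $(t,x)\mapsto(\chi(A)t,Ax)$. We call the data {\bf symmetric} if $g$ and the scalar unknowns are invariant and $A^*a=\chi(A)a$ for all $A\in G$. All our equations preserve this symmetry, and all spaces of unknowns and equations are restricted accordingly. In both cases there is no invariant spherical harmonic of degree one.

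\section{Description of the Symmetric Beltrami Fields}

Put $\sigma_i=\rho_i(0)$, $(r_1,r_2,r_3)=(1,2,4)$ and
$$B_1=\{r<1\},\qquad B_2=\{1<r<2\},\qquad B_3=\{2<r<4\}.$$
In case (A) the background density $\rho_*$ equals $\sigma_i$ on $B_i$ and $\sigma_4=0$ outside. In case (B) it is $\rho_*=3W^5$, where $W=(1+r^2)^{-1/2}$. Let $U_*$ be the decaying solution of $\triangle U_*=\rho_*$. Then $U_*'(r)>0$ for $r>0$, and $U_*=-W$ in case (B).

We need flows on three domains $\Omega$, each with a chosen spherical harmonic $Y$:
$$\text{(A):}\quad(B_1,\ x_3/r)\ \text{ and }\ (B_2,\ x_1x_2/r^2),\qquad\qquad\text{(B):}\quad(\R^3,\ x_1x_2x_3/r^3).$$
Call a field on $\Omega$ admissible if it is symmetric, is tangent to $\pa\Omega$, and lies in $H^2(\Omega)$, or in $H^2_{3/4}$ when $\Omega=\R^3$. For constant density the fields below are those of \cite{CK}.

\begin{lemma}\label{eigen}
For each of the three domains there are $\la_*>0$ and a smooth admissible field $a_*$ with
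$$\curl a_*=\la_*\rho_*a_*,\qquad\int\rho_*|a_*|^2=1,\qquad x\cdot a_*=f(r)Y,$$
where $f$ has no zero in the open radial interval of $\Omega$. Moreover, if $\dot a$ is admissible, $\dot\la\in\R$, and
\begin{equation}\label{lineig}
\curl\dot a-\la_*\rho_*\dot a=\dot\la\rho_*a_*,\qquad\int\rho_*\dot a\cdot a_*=0,
\end{equation}
then $\dot a=0$ and $\dot\la=0$.
\end{lemma}

\begin{proof}
Expand a solution of $\curl a=\la\rho_*a$, $\la>0$, in vector harmonics. The part of degree zero is curl free, so it vanishes. A component of degree $l\ge1$ has the form
$$a=v(r)\,{*d}Y_l+v_1(r)Y_l\,dr+v_2(r)\,dY_l,$$
where $*$ and $d$ act on the unit sphere. Its curl is
$$(v_2'-v_1)\,{*d}Y_l-l(l+1)r^{-2}vY_l\,dr-v'\,dY_l .$$
So the equation is equivalent to $\la\rho_*v_1=-l(l+1)r^{-2}v$, $\la\rho_*v_2=-v'$ and
\begin{equation}\label{ode}
-\Big(\frac{v'}{\rho_*}\Big)'+\frac{l(l+1)}{r^2\rho_*}\,v=\la^2\rho_*v .
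\end{equation}
Tangency means that $v=0$ on $\pa\Omega$. An admissible field has $\int\rho_*|a|^2<\infty$, so $v$ has finite energy $\int(v'^2+l(l+1)r^{-2}v^2)\rho_*^{-1}dr$. Since $r^2\rho_*^2\to0$ at each singular endpoint, (\ref{ode}) has discrete spectrum $\Lambda_{l,1}<\Lambda_{l,2}<\cdots$. The lowest eigenvalue is positive and simple, has a positive eigenfunction, and increases strictly with $l$.

We take $\la_*^2=\Lambda_{l,1}$ with $l$ the degree of $Y$, and build $a_*$ from the lowest eigenfunction and $Y$. Near the origin $v/r^{l+1}$ is an analytic function of $r^2$, so $v\,{*d}Y$ is smooth. Hence so is $a_*=v\,{*d}Y+(\la_*\rho_*)^{-1}\curl(v\,{*d}Y)$. On $\R^3$, infinity is a regular singular point of (\ref{ode}), with solutions of size $r^2$ and $r^{-6}$. Finite energy selects the second. Thus $\pa^ja_*=O(r^{-3-j})$.

A symmetric field involves only harmonics with $Y_l\circ A=\chi(A)Y_l$. In case (A) those of degree one are the multiples of $x_3/r$, and those of degree two are the multiples of $x_1x_2/r^2$. In case (B) there are none of degree one or two, and those of degree three are the multiples of $x_1x_2x_3/r^3$. Degrees higher than that of $Y$ have larger eigenvalues. On $B_2$ we must also exclude degree one, which follows from
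$$\Lambda_{1,1}<\Lambda_{2,1}\le\sigma_2^{-2}(\pi^2+6)<4\pi^2\sigma_2^{-2}\le\Lambda_{1,2}.$$
Therefore the admissible solutions with $\la=\la_*$ are the multiples of $a_*$.

Now pair the first equation in (\ref{lineig}) with $a_*$ and integrate by parts. The boundary term at infinity vanishes by the decay of $a_*$. On a boundary sphere it is $\pm\oint\dot a\wedge a_*$. Both curls are tangent to that sphere, so both forms restrict to exact forms and the term vanishes. Hence $\dot\la=0$. Then $\dot a$ is a multiple of $a_*$, and so $\dot a=0$.
\end{proof}

Let $k_*$ be the decaying solution of (\ref{newton}) for $\rho=\rho_*$ and $a=a_*$. The operator $x\cdot\curl$ involves only derivatives tangent to the spheres and commutes with $\triangle$. Hence $\triangle(x\cdot\curl w_*)=4\la_*\rho_*^2fY$ on each flow domain, and there are no other sources. The radial Green's function of $-\triangle$ in degree $l$,
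$$K_l(r,r')=\frac{1}{2l+1}\,\frac{\min(r,r')^l}{\max(r,r')^{l+1}},$$
is positive. It follows that, for $r>4$,
\begin{equation}\label{twist}
x\cdot\curl w_*=\begin{cases}c_1x_3r^{-3}+c_2x_1x_2r^{-5},\quad c_1c_2\ne0,&\text{in case (A)},\\ c(r)\,x_1x_2x_3,\quad c(r)\ne0,&\text{in case (B)}.\end{cases}
\end{equation}

\section{Linearization at the Flat Metric}

This section and the next treat case (A). The two inner layers will carry Beltrami flows and the outer layer will be at rest. Fix the integer $s=m+3\ge7$. On $H^s(S^2)$ we use the inner product
$$\langle f,f'\rangle_s=\sum_{|I|\le s}\oint_{S^2}Z^If\;Z^If',$$
where $Z^I$ runs over the words in the three standard rotation fields. It is diagonal in spherical harmonics, with a weight that depends only on the degree.

The free data are $G$-invariant functions $z=(z_1,z_2,z_3)\in H^s(S^2)^3$. Write $z_j=\bar z_j+\eta_j$, where $\bar z_j$ is the mean. The function $\eta_j$ is the radial displacement of the sphere $r=r_j$. The means fix the constants $E_i=1+\ka e_i$ of the three layers through the triangular system
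$$\varsigma_jr_j^2\big[\sigma_j(e_j-U_*(r_j))-\sigma_{j+1}(e_{j+1}-U_*(r_j))\big]=\bar z_j,\qquad(\varsigma_1,\varsigma_2,\varsigma_3)=(1,1,-1).$$

Choose a bounded, rotation equivariant, linear extension $\eta\mapsto\zeta\in H^{s+1/2}(\R^3)$ that preserves smoothness, with $\zeta=\eta_j$ on $r=r_j$ and with support in $\frac12<r<5$. Set
$$\Phi(x)=x+\zeta(x)\,x/r,\qquad F=\na\Phi .$$
The layers of the star are $\Phi(B_i)$. We move the equations to the fixed domains by composing each component of $k$ with $\Phi$, which gives $\hat k$, and by pulling back the flow as a $1$-form. In this section and the next, $a$ denotes the pulled back form, so the original components are $\tilde a=F^{-T}a$. Put
\begin{equation}\label{piola}
J=(\det F)F^{-1}j(\hat k,\tilde a).
\end{equation}
Then (\ref{beltrami}) and the tangency of the velocity become
\begin{equation}\label{pulled}
\curl a=\la_iJ\ \text{ in }B_i,\qquad J\cdot\nu=0\ \text{ on }\pa B_i\qquad(i=1,2),
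\end{equation}
where $\nu$ is the outward unit normal.

Let $\mathcal H^\alpha_\beta$ be defined like $H^\alpha_\beta$, but with jumps allowed across the three spheres. Let $X=\mathcal H^{s+1/2}_{3/4}\cap H^2_{loc}(\R^3)$. By the Fact and regularity for the transmission problem, $\triangle:X\to\mathcal H^{s-3/2}_{11/4}$ is an isomorphism.

\begin{proposition}\label{bulk}
For $(z,\mu,\tau)$ near zero, the scaled system and (\ref{pulled}) have a symmetric solution $\hat k\in X$, $a|_{B_i}\in H^{s-1/2}(B_i)$, $\la_i\in\R$. It depends smoothly on $(z,\mu,\tau)$, and at zero it is given by $k_*$ and the pairs $(a_*,\la_*)$.
\end{proposition}

\begin{proof}
Let $\PP$ be the Helmholtz projection onto the divergence free fields tangent to $\pa B_i$. We impose
\begin{equation}\label{proj}
\curl a-\la_i\PP J=0,\qquad(1-\PP)J=0,\qquad\int_{B_i}\rho_*a\cdot a_*=1,
\end{equation}
which implies (\ref{pulled}). (Dividing by the amplitude $\ep$ and normalizing in this way is the device of \cite{CR}.) The first expression lies in the space of divergence free $H^{s-3/2}$ fields with no flux through any boundary sphere. The second lies in the space of $H^{s-1/2}$ gradients. Since $B_i$ is simply connected, $a\mapsto(\curl a,(1-\PP)a)$ is an isomorphism from $H^{s-1/2}(B_i)$ onto the product of these spaces \cite{Sch}.

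The matrix $F-\mathrm{Id}$ belongs to $H^{s-1/2}(\R^3)$ and has compact support. By the multiplication properties, the scaled system is therefore a smooth map into $\mathcal H^{s-3/2}_{11/4}$, and (\ref{proj}) is smooth as well.

At $\mu=0$ the equations (\ref{proj}) do not contain $\hat k$, so the linearization in $(\hat k,a,\la_i)$ is triangular. The block for $\hat k$ is $-\frac12\triangle$. The block for $(a,\la_i)$ is Fredholm of index zero, because $\la_i\PP J$ contributes a compact operator. An element of its kernel is admissible and satisfies (\ref{lineig}), so the block is invertible by Lemma \ref{eigen}. The Implicit Function Theorem applies.
\end{proof}

It remains to match the pressures $p_i=P_i(h)$ of the layers. With $p_4=0$, define functions on $S^2$ by
$$\cF_j(z,\mu,\tau)=\varsigma_jr_j^2\,\ka^{-1}(p_j-p_{j+1})\big|_{r=r_j},\qquad j=1,2,3 .$$
We separate the part that involves the flow. In the two inner layers let $h^0=E_i\sqrt{-g^{00}}$ be the value of $h$ at $a=0$, and let
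$$\Pi_i=\ep^{-2}\big(P_i(h)-P_i(h^0)\big).$$
Since $g^{0i}$ is divisible by $\ep$, the difference $h^2-(h^0)^2$ is divisible by $\ep^2$. So $\Pi_i$ is a smooth function of $\hat k$, $\tilde a$ and the parameters. From (\ref{flow}),
\begin{equation}\label{dPi}
\frac{\pa\Pi_i}{\pa\tilde a}=-\frac{j}{\sqrt{-\det g}} .
\end{equation}
Now
$$\cF=\cA+\tau^2\cB,\qquad\cB=\big(r_1^2(\Pi_1-\Pi_2)|_{r=r_1},\ r_2^2\,\Pi_2|_{r=r_2},\ 0\big).$$
The map $\cA$ involves only the traces of $\hat k$, so it is smooth with values in $H^s$. The map $\cB$ involves the traces of $a$ and $F$, and takes values only in $H^{s-1}$.

\begin{lemma}\label{positive}
We have $\cA(0,0,0)=0$, and $L=\pa_z\cA(0,0,0)$ satisfies $\langle Lz,z\rangle_s\ge c_0\|z\|_s^2$ for some $c_0>0$ and all $G$-invariant $z$.
\end{lemma}

\begin{proof}
At $\mu=\tau=0$ we have $\ka^{-1}p_i=\sigma_i(e_i-U\circ\Phi)$, where $U$ is the Newtonian potential of the deformed layers. Put $d_j=\sigma_{j+1}-\sigma_j$, whose sign is $\varsigma_j$. Then
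$$\cA_j=\bar z_j+|d_j|r_j^2\,(U\circ\Phi-U_*)\big|_{r=r_j}.$$
So $\cA(0,0,0)=0$, and $L$ is the identity on constants. The first variation of the density is $-\sum d_i\eta_i\delta_{r=r_i}$. Hence on harmonics of degree $l\ge1$,
$$(L\eta)_j=|d_j|r_j^2\Big[U_*'(r_j)\eta_j+\sum_iK_l(r_j,r_i)\,d_ir_i^2\eta_i\Big].$$
In $\sum_j\eta_j(L\eta)_j$ the terms $\eta_1\eta_3$ and $\eta_2\eta_3$ cancel, because $d_1,d_2>0>d_3$. The matrix $(K_l(r_j,r_i))_{i,j\le2}$ is positive definite. Therefore
$$\sum_j\eta_j(L\eta)_j\ge\sum_{j=1,2}d_jr_j^2U_*'(r_j)\eta_j^2+16\sigma_3\Big(U_*'(4)-\frac{4\sigma_3}{2l+1}\Big)\eta_3^2 .$$
Finally $U_*'(4)\ge\frac{\sigma_3}{16}\int_2^4r^2dr=\frac76\sigma_3$, so the form is uniformly positive for $l\ge2$. The degree $l=1$, which contains the translations, is excluded by $G$.
\end{proof}

\section{Derivation of the Interface Estimate}

Although $\cB$ loses a derivative, its top order part has the same sign as $L$. The proof uses Alinhac's good unknown \cite{Al} and is modeled on energy estimates for free liquid surfaces \cite{CL}.

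\begin{lemma}\label{key}
There is a constant $C$ such that $\langle\cB(z,\mu,\tau),z\rangle_s\ge-C$ for all smooth $G$-invariant $z$ with $\|z\|_s+|\mu|+|\tau|$ sufficiently small.
\end{lemma}

\begin{proof}
The words of length less than $s$ contribute bounded terms. Let $D=Z^I$ with $|I|=s$, acting on Cartesian components. Let $\Omega$ be $B_1$ or $B_2$, and let $\Pi$ be the corresponding $\Pi_i$. By the form of $\cB$, it suffices to show that
\begin{equation}\label{goal}
\oint_{\pa\Omega}\frac{x\cdot\nu}{r}\,D\zeta\;D\Pi\ge-C .
\end{equation}

Write $a=\na\psi+b$, where $b=\PP a$ and $\psi$ has mean zero. Note that $\curl b=\la_iJ$. By Proposition \ref{bulk} and the estimate for the div-curl system,
$$\hat k,\ \Phi,\ \psi,\ b\ \text{ are bounded in }H^{s+1/2}(\Omega),\qquad F,\ a,\ \tilde a,\ J\ \text{ are bounded in }H^{s-1/2}(\Omega).$$
The matrix
$$M=\frac{\pa J}{\pa a}=(\det F)\,F^{-1}\frac{\pa j}{\pa\tilde a}\,F^{-T}$$
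is close to $\sigma_i\,\mathrm{Id}$ in $H^{s-1/2}$. Since $z$ is smooth, so is $\Phi$. Differentiating $\dv J=0$, $J\cdot\nu=0$ along a rotation field $Z$ then gives a linear conormal problem for $Z\psi$, with coefficients $M$ and with data in divergence form of class $H^{s-1/2}$. Hence $Z\psi\in H^{s+1/2}(\Omega)$. This justifies the computations below. We use no bound for this last norm.

Call a quantity \emph{controlled} if it is bounded in $L^2(\Omega)$ and in $L^2(\pa\Omega)$, uniformly in $(z,\mu,\tau)$. Write $\approx$ for equality up to controlled terms. The rotation fields are tangent to $\pa\Omega$. So, by the trace theorem, up to $s$ rotation derivatives of $\hat k,\Phi,\psi,b$ are controlled, and so are up to $s-1$ rotation derivatives of $F,a,\tilde a,J$. When $D$ is applied to a product or a composition, every factor but one in each term carries at most $s/2$ derivatives and is uniformly bounded. Also $[D,\pa_i]$ is a sum of operators $Z^{I'}\pa_j$ with $|I'|\le s-1$.

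Define the controlled quantities
$$\xi=F^{-1}D\Phi,\qquad\Psi=D\psi-a\cdot\xi .$$
With $(\na\xi)^i_j=\pa_j\xi^i$, we have $DF\approx F\,\na\xi$ and $Da\approx\na D\psi$. Differentiating $F^T\tilde a=a$ gives
$$F^TD\tilde a\approx\na D\psi-(\na\xi)^Ta\approx\na\Psi .$$
Therefore (\ref{dPi}) and (\ref{piola}) imply
\begin{align}
D\Pi&\approx-c\,J\cdot\na\Psi,\qquad c=\big(\det F\,\sqrt{-\det g}\,\big)^{-1},\label{DPi}\\
DJ&\approx(\dv\xi)J-(J\cdot\na)\xi+M\na\Psi\approx\curl(J\times\xi)+M\na\Psi.\label{DJ}
\end{align}

Let $\dot J$ be the iterated Lie derivative of $J$ along the word $I$. Then $\dot J\approx DJ$, and $\dot J$ is divergence free and tangent to $\pa\Omega$. Put $J'=\dot J-\curl(J\times\xi)$, so that $J'\approx M\na\Psi$ by (\ref{DJ}). For any function $\varphi$, since $J\cdot\nu=0$,
$$\int_\Omega J'\cdot\na\varphi=-\oint_{\pa\Omega}\big((J\times\xi)\times\na\varphi\big)\cdot\nu=-\oint_{\pa\Omega}(\xi\cdot\nu)\,J\cdot\na\varphi .$$
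Let $c'=x\cdot F^{-1}x/r^2$, which equals $1$ near the origin. The function $\vartheta=c/c'$ is close to $1$ in $C^1(\overline\Omega)$. Taking $\varphi=\vartheta\Psi$, we obtain
\begin{equation}\label{energy}
-\oint_{\pa\Omega}\vartheta\,(\xi\cdot\nu)\,J\cdot\na\Psi\ \ge\ \int_\Omega\vartheta\,M\na\Psi\cdot\na\Psi-C\big(1+\|\na\Psi\|_{L^2(\Omega)}\big)\ \ge\ -C' .
\end{equation}

On $\pa\Omega$, the difference $D\Phi-(D\zeta)x/r$ contains at most $s-1$ derivatives of $\eta$. Hence
$$\xi\cdot\nu=c'\,\frac{x\cdot\nu}{r}\,D\zeta+f_0,$$
with $f_0$ bounded in $H^1(\pa\Omega)$. Since $J$ is tangent to $\pa\Omega$ and $\Psi$ is controlled, integration by parts on $\pa\Omega$ shows that $\oint\vartheta f_0\,J\cdot\na\Psi$ is bounded. By (\ref{DPi}), the left sides of (\ref{goal}) and (\ref{energy}) thus differ by a bounded amount. This proves (\ref{goal}).
\end{proof}

We now solve the interface conditions by a Galerkin argument in the manner of T. Kato \cite{Ka}.

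\begin{proposition}\label{liquid}
For all small $\mu,\tau>0$ there is a stationary, asymptotically flat perfect fluid solution with the layers, regularity and pressure described in (A). Its data $(z,\hat k,a,\la_i)$ lie within $O(\mu+\tau)$ of the background data in the norms of Proposition \ref{bulk}.
\end{proposition}

\begin{proof}
Let $V_d$ be the space of $G$-invariant $z$ made of harmonics of degree at most $d$. For $z\in V_d$ with $\|z\|_s=R$, Lemmas \ref{positive} and \ref{key} give
$$\langle\cF,z\rangle_s\ge c_0R^2-CR(R^2+\mu+\tau)-C\tau^2 ,$$
with $C$ independent of $d$. This is positive if $R=C_1(\mu+\tau)$, with $C_1$ large and $\mu+\tau$ small. By Brouwer's theorem, the projection of $\cF$ to $V_d$ vanishes at some $z^{(d)}\in V_d$ with $\|z^{(d)}\|_s\le R$.

Let $d\to\infty$. Along a subsequence, $z^{(d)}$ and the corresponding solutions of Proposition \ref{bulk} converge weakly, and hence locally in $C^2$ up to the spheres from each side. The limit obeys the same bounds and solves the scaled system and (\ref{pulled}). Its pressure jumps are $G$-invariant and orthogonal to every $V_d$, so they vanish.

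In each layer $\dv_gT=0$. On each interface, and on the surface, the velocity is tangent and the pressure is continuous. So $\dv_gT=0$ in distributions. By Sobolev embedding the solution is piecewise $C^m$ and $g$ is $C^{1,1}$. The Reduction Lemma gives (\ref{einstein}).

Finally, $p/\ka$ is $C^1$ close on each $B_i$ to $\sigma_i(e_i-U_*)$, with $e_i$ taken at $z=0$. These functions form a continuous, decreasing radial profile that vanishes at $r=4$ with nonzero slope. Since $p=0$ on the surface, we get $0<p<\rho$ inside the star.
\end{proof}

\section{Construction in Case $\Omega=\R^3$}

In case (B) there is no free boundary. We use a single Beltrami flow with $E=1$ and the equation of state
$$n=3\Theta^q,\qquad p=\frac{\ka\,n\Theta}{q+1},\qquad\Theta=\frac{h-1}{\ka}.$$
This is a polytrope of index $q$. We let $q$ be an unknown, in order to remove the obstruction that comes from the scale invariance of the equation $\triangle W+3W^5=0$.

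\begin{proposition}\label{gas}
For all small $\mu,\tau>0$ there is a smooth stationary, asymptotically flat perfect fluid solution with this equation of state and with $\Theta$ comparable to $W$. As $(\mu,\tau)\to0$, its data $(k,a,\la,q)$ tend to $(k_*,a_*,\la_*,5)$ in the norms below.
\end{proposition}

\begin{proof}
Write $a=\na\psi+b$. The unknowns are the numbers $q,\la,c$ and
$$k_{00}\in\R W\oplus H^{s+1}_{5/4},\qquad k_{ij},\,w\in H^{s+1}_{3/4},\qquad b\in H^s_{3/4},\qquad\psi\in H^{s+1}_{-1/4}/\R .$$
We impose the scaled system, the normalization $k_{00}(0)=2$, and
\begin{equation}\label{gasflow}
b-\la\curl(-\triangle)^{-1}j=0,\qquad n^{-1}\dv j-cW^2=0,\qquad\int\rho_*a\cdot a_*=1 .
\end{equation}
The $00$ equation takes values in $H^{s-1}_{13/4}$ and the other scaled equations in $H^{s-1}_{11/4}$. The first two expressions in (\ref{gasflow}) take values in $H^s_{3/4}$ and $H^{s-1}_{7/4}$.

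We check that this is a smooth map near the background. By (\ref{flow}), $\Theta-\frac12k_{00}$ is a smooth function of $(k,a,\mu,\tau)$. It vanishes to second order at $(k,a)=0$, and identically at $\mu=\tau=0$. So it lies in $H^s_{3/2}$, and $\Theta/W$ is close to $1$ in $\R\oplus H^s_{1/4}$. Thus $n$ depends smoothly on the unknowns as an element of $H^s_4$, and
$$n^{-1}\dv j=\dv(j/n)+q\,\na\log\Theta\cdot j/n,\qquad j/n\in H^s_{3/4}.$$
The nonlinear metric terms in the $00$ equation decay at rate at least $\frac72$. This proves the claim. The background solves the equations at $\mu=\tau=0$, with $c=0$, with $b$ defined by the first equation in (\ref{gasflow}), and with $\psi$ a potential for the curl free field $a_*-b$.

The linearization there is triangular, with three diagonal blocks.

The first block acts on $(\dot V,\dot q)$, where $V=k_{00}/2$. Up to constant factors it is
$$(\dot V,\dot q)\mapsto\big(\triangle\dot V+15W^4\dot V+3\dot q\,W^5\log W,\ \dot V(0)\big).$$
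It is Fredholm of index zero, by the Fact and because $\int\triangle W\ne0$. The decaying solutions of $\triangle\dot V+15W^4\dot V=0$ are spanned by the $\pa_iW$ and $W_0=\frac12W+x\cdot\na W$ \cite{BE}. The group $G$ removes the $\pa_iW$. Integration by parts gives $\int W_0W^5\log W=\frac1{12}\int W^6\ne0$. Pairing with $W_0$ therefore shows that $\dot q=0$ on the kernel. Then $W_0(0)\ne0$ shows that $\dot V=0$.

The second block acts on $(\dot b,\dot\psi,\dot\la,\dot c)$. Consider
$$\mathcal D=\rho_*^{-1}\dv(\rho_*\na\,\cdot)=\triangle-\frac{5\,x\cdot\na}{1+r^2}\ :\ H^{s+1}_{-1/4}\to H^{s-1}_{7/4}.$$
Its indicial growth rates $\gamma$ solve $\gamma(\gamma-4)=l(l+1)$, so none lies in $(0,4)$. By \cite{LM}, an elliptic operator of this type is Fredholm at every non-indicial weight, and its kernel does not change between consecutive indicial weights. At growth rate $\frac14$, integration by parts shows that the kernel consists of the constants. The operator is symmetric for $\rho_*dx$, and the dual growth rate is $\frac{15}4$. Hence its range is $\{f:\int\rho_*f=0\}$, and $(\dot\psi,\dot c)\mapsto\mathcal D\dot\psi-\dot cW^2$ is an isomorphism.

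The operator $\dot a\mapsto\curl(-\triangle)^{-1}(\rho_*\dot a)$ maps $H^s_{3/4}$ into $H^{s+1}_{7/4}$, so it is compact on $H^s_{3/4}$. Thus the second block has index zero. For an element of its kernel, integrating the second equation against $\rho_*$ gives $\dot c=0$, so $\dv(\rho_*\dot a)=0$. The curl of the first equation then gives (\ref{lineig}). By Lemma \ref{eigen}, $\dot a=0$ and $\dot\la=0$. Hence $\dot b=0$ and $\dot\psi$ is constant.

The third block, for $k_{ij}$ and $w$, is $-\frac12\triangle$. So the Implicit Function Theorem gives a solution for all small $\mu,\tau$.

Integrating $\dv j=cnW^2$ over $\R^3$ gives $c=0$. The curl of the first equation in (\ref{gasflow}) then gives (\ref{beltrami}), and the Reduction Lemma gives (\ref{einstein}). Since $\tau^2|j/n|^2/\Theta$ is uniformly small, $n^{-1}\pa j/\pa a$ is close to the identity. So (\ref{beltrami}) and $\dv j=0$ form an elliptic system for $a$. Elliptic regularity, applied in turn to this system and to (\ref{reduced}), shows that the solution is smooth. Clearly $0<p<\rho$ and $\rho=O(r^{-q})$.
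\end{proof}

\section{Proof of the Main Theorem}

We show that the solutions of Propositions \ref{liquid} and \ref{gas} have the remaining properties when $\mu,\tau>0$ are small enough. Write
$$g=-N^2(dt+\theta)^2+\gamma,$$
where $\theta=-g_{0i}dx^i/N^2$ and $\gamma$ is a metric on $\R^3$. On $\{r>5\}$, as $(\mu,\tau)\to0$, we have
\begin{equation}\label{limits}
\gamma\to\delta,\qquad(N-1)/\ka\to U_*,\qquad\theta/(\ka\ep)\to-w_*\qquad\text{in }C^3_{loc}.
\end{equation}

A Killing field satisfies a linear ODE for its $1$-jet along every curve. So it vanishes on a connected layer if it vanishes on an open subset, or on a timelike boundary hypersurface of that layer. By continuity across the interfaces, a Killing field of the spacetime that vanishes on an open set vanishes everywhere.

\begin{lemma}\label{commuting}
For small $\mu,\tau>0$, every Killing field on $\R\times\{r>5\}$ that commutes with $\pa_t$ is a constant multiple of $\pa_t$.
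\end{lemma}

\begin{proof}
Such a field projects to a Killing field of $\gamma$ that preserves $N$ and $d\theta$. If the projection is zero, the field is $f\pa_t$, and Killing's equation makes $f$ constant.

Suppose there are nonzero projections along a sequence $(\mu,\tau)\to0$. Normalize their $1$-jets at a point. By (\ref{limits}) and the ODE above, a subsequence converges in $C^1_{loc}$ to a nonzero Euclidean Killing field $Z$ that preserves $U_*$ and $dw_*$. Since $U_*'>0$, the field $Z$ is a rotation about the origin. It therefore annihilates $x\cdot\curl w_*$, and so it annihilates each spherical harmonic in (\ref{twist}).

In case (A), a rotation that annihilates $x_3$ is a multiple of $x_1\pa_2-x_2\pa_1$, which does not annihilate $x_1x_2$. In case (B), the three standard rotations send $x_1x_2x_3$ to linearly independent polynomials. In both cases $Z=0$, which is a contradiction.
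\end{proof}

This gives the assertion about the vacuum exterior in (A). Now let $K$ be any Killing field of the spacetime, and work in the innermost flow region. By (\ref{einstein}), $K$ preserves $\rho$, $p$ and $u$, and hence $h$, $n$ and $\pi$. Equation (\ref{beltrami}) says that
$$d\pi=\la\,i_{nu}\,i_{\pa_t}\mathrm{vol}_g .$$
Its Lie derivative along $K$ shows that $[K,\pa_t]$ is parallel to $u$. This bracket is itself a Killing field, so it annihilates $h$. On the other hand,
$$\frac{u(h)}{\ka\ep}\to-a_*\cdot\na U_*=-\frac{U_*'(r)}{r}f(r)Y\not\equiv0$$
by Lemma \ref{eigen}. Hence $[K,\pa_t]$ vanishes on an open set, and so everywhere. By Lemma \ref{commuting}, $K$ is a constant multiple of $\pa_t$.

It remains to compute the angular momentum in case (A). In the vacuum exterior the twist form $N^3{*_\gamma}d\theta$ is closed. Write it as $\ka\ep\,d\phi$, with $\phi\to0$ at infinity. The total angular momentum is a nonzero constant times the dipole coefficient of the twist potential $\ka\ep\phi$ \cite{Ha}.

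On $\{r>5\}$ we have $\phi\to\phi_*$ in $H^{s+1/2}_{3/4}$, where $\na\phi_*=-\curl w_*$. By (\ref{twist}),
$$\phi_*=\tfrac12c_1x_3r^{-3}+\tfrac13c_2x_1x_2r^{-5}.$$
Since $d\theta$ is closed, $\dv_\gamma(N^{-3}\na_\gamma\phi)=0$. Hence, on this region,
\begin{equation}\label{boot}
\|\triangle\phi\|_{H^{s-3/2}_{\beta+11/4}}\le C\ka\|\phi\|_{H^{s+1/2}_\beta}.
\end{equation}
Let $\phi'$ be $\phi$ multiplied by a fixed radial cutoff that is supported in $\{r>5\}$ and equals $1$ near infinity. We have $\phi'\circ A=\chi(A)\phi'$, so $\int\triangle\phi'=0$. By (\ref{boot}) with $\beta=\frac34$ and the Fact, $\phi'$ is uniformly bounded in $H^{s+1/2}_{3/2}$. By (\ref{boot}) with $\beta=\frac32$, it follows that $\triangle\phi'\to\triangle\phi_*'$ in $H^{s-3/2}_{17/4}$. The Fact and the symmetry now give
$$\phi=c\,x_3r^{-3}+O(r^{-9/4}),\qquad c=-\frac1{4\pi}\int x_3\,\triangle\phi'\ \longrightarrow\ \tfrac12c_1\ne0 .$$
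So the angular momentum is not zero for small $\mu,\tau>0$. This completes the proof of the Main Theorem. \hfill$\Box$

\end{document}
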